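# Universality for sandpile groups at all primes up to $n^{o(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be the sandpile group of the random graph $G(n,q)$. We prove that the Sylow $p$-subgroups of $S$, for all primes $p\le y$ at once, are close in total variation to independent copies of their Haar-model limits if and only if $y=n^{o(n)}$. In particular, the number of spanning trees satisfies the Erdős–Kac law. The proof rests on an entropic replacement argument, which shows that the number of spanning trees has maximal entropy up to a power of $\log n$.

## 1 Overview

The cokernel of a large random integer matrix is expected to look, at each prime, like the cokernel of a Haar random $p$-adic matrix. Different primes are expected to behave independently. Most universality theorems test this prediction after reduction to a fixed finite ring. One example is the theorem of Lvov [L], who replaces the columns of an i.i.d. matrix by uniform columns one at a time.

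The determinant of an $n\times n$ matrix with bounded entries has about $n\log n$ digits, so a fixed ring sees very little of the cokernel. There is also an obstacle to letting the ring grow. A column of zeros and ones takes only $2^n$ values, and it cannot resemble a uniform column modulo a prime much larger than $2^n$.

The purpose of this paper is to pass this obstacle and to find the exact range of primes in which the prediction holds. We treat the Laplacian of a random graph, which is symmetric and has dependent diagonal entries.

### 1.1 Introduction

**Haar random symmetric matrices.** By [CKLPW], the cokernel of a Haar random symmetric matrix over $\mathbb Z_p$ converges in law, as the size grows, to
$$\mu_p(B)=\frac{\#\{\text{perfect symmetric pairings on }B\}}{|B|\,|\mathrm{Aut}\,B|}\prod_{i\ge1}(1-p^{1-2i}).$$
Let $\mathfrak S_p\sim\mu_p$ be independent, and put $\mathfrak S_{\le y}=\prod_{p\le y}\mathfrak S_p$. The formula gives
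$$\mu_p(\mathbb Z/p)=p^{-1}+O(p^{-2}),\qquad \mu_p(\{0,\mathbb Z/p\})=1-O(p^{-2}).\tag{1.1}$$
We use two further results of [CKLPW]. Summing over isomorphism classes of $p$-groups $\Gamma$ with a perfect symmetric pairing, and counting only automorphisms that preserve the pairing,
$$\sum_\Gamma\frac1{|\Gamma||\mathrm{Aut}\,\Gamma|}=\prod_{i\geq1}(1-p^{1-2i})^{-1}.\tag{1.2}$$
For every finite abelian $p$-group $A$,
$$\mathbb E\,\#\mathrm{Sur}(\mathfrak S_p,A)=|\wedge^2A|.\tag{1.3}$$

#### 1.1.1 Universality: the main results

Fix $0<q<1$, and let $G\sim G(n,q)$. The sandpile group $S$ is the cokernel of the reduced Laplacian of $G$. Except with exponentially small probability, $G$ is connected and $|S|$ is the number $\tau$ of spanning trees. Write $S_{\le y}$ for the product of the Sylow $p$-subgroups of $S$ with $p\le y$.

**Theorem 1.1.** *Uniformly in $y\ge2$,*
$$d_{TV}(S_{\le y},\mathfrak S_{\le y})\le C\,\frac{\log y}{n\log n}+o(1).$$
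*Moreover, this distance tends to $0$ if and only if $\log y=o(n\log n)$.*

**Corollary 1.2.**

* *(A) If $\omega(\tau)$ is the number of primes dividing $\tau$, then $(\omega(\tau)-\log n)/\sqrt{\log n}$ converges in law to a standard Gaussian.*
* *(B) For each $\delta>0$, the number $\tau$ has a prime factor larger than $n^{\delta n}$ with probability at least $1-C\delta-o(1)$.*

Along the way we prove the following bound on Shannon entropy. Here $\log\tau$ is read as $0$ when $\tau=0$.

**Theorem 1.3.** *There is an absolute constant $C$ such that $H(\tau)\ge\mathbb E\log\tau-(\log n)^C$ for large $n$.*

Since $\mathbb E\log\tau\sim n\log n$, this is optimal apart from the exponent $C$.

*Remark.* At most $1/\delta$ prime factors of $\tau$ exceed $n^{\delta n}$. Theorem 1.1 shows that these cannot be independent, but it does not determine their joint law. We do not prove a local limit theorem for $\tau$, and we do not treat the distribution of the pairing on $S$.

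#### 1.1.2 Method of proof

We make the last few vertices into sinks and release them in batches. At each stage we measure how far a tuple of elements of the current cokernel is from uniform, in relative entropy. A replacement argument shows that the rows of the sinks are essentially no less uniform than basis vectors. An inequality for sums of dilates shows that they are strictly more uniform. Releasing the sinks turns their rows into basis vectors, so the gain can be iterated.

The resulting estimate is not exact, but it allows us to discard events of probability $\exp(-(\log n)^C)$ in a uniform model. For large primes we combine it with a sieve and a resampling of one row in three parts. For small primes we compute moments, uniformly in the target group.

#### 1.1.3 Related work

Wood [W] proved Theorem 1.1 for fixed $y$. She asked about primes that are large compared with $n$, and about the dependence of her moment estimates on the target group. For $q=1/2$, Nguyen and Wood [NW] found the law of the $p$-rank for a single prime $p\le\exp(n^c)$, and the probability that $S$ is cyclic. For much larger primes, their method shows that the $p$-rank is at most one, but it does not say whether $p$ divides $\tau$. At fixed primes, Shen [Sh] gave effective bounds for symmetric matrices, and Jung, Lee and Yu [JLY] found the sparsity threshold. Theorem 1.1 is the analogue for $S$ of Kubilius's model of a random integer [Ku].

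Several tools are borrowed.

* Reshuffling edges among a few vertices is used in [NW], and column replacement in [L].
* Lemma 3.1 is in the spirit of the sum-difference method of Katz and Tao [KT].
* Lemma 3.5 uses entropic sumset calculus [KV, T] and Bukh's treatment of dilates [Bu]; see also [GGMT, Lemma A.3]. Its role resembles flattening in [BG].
* Conditioning on extra samples to reduce correlation appears in [RT].
* Section 4 uses the Kleitman–Winston algorithm [KW].
* Section 5 uses box norms [G], and uses sieve weights much as in [GT].

#### 1.1.4 Outline of the paper

In §2 we state the entropy estimate, and deduce the main results from it and from two propositions. The estimate is proved in §3. The two propositions are proved in §4 and §5. Section 4 may be read independently of §3 and §5.

## 2 The entropy estimate and its consequences

### 2.1 Preliminary definitions

Put $\lambda=\log n$, and assume that $n$ is large. The constants $C,c>0$ may depend on $q$. The symbol $\mathrm{plog}$ stands for a quantity at most $\lambda^{C}$ with an absolute exponent. We write $d(m)$ for the number of divisors of $m$, $\|t\|$ for the distance from $t$ to $\mathbb Z$, and $\mathrm e(t)=e^{2\pi it}$.

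An event is *negligible* if its probability is $O(n^{-10})$. All entropies and logarithms below are $O(n^4)$. Negligible events therefore change them by $O(1)$ on average, and we ignore such events in entropy computations. We use the Gibbs inequality and one consequence of it:
$$\mathbb E_Pf\le KL(P\|Q)+\log\mathbb E_Qe^f,\qquad P(\mathcal E)\le\frac{KL(P\|Q)+\log2}{\log(1/Q(\mathcal E))}.\tag{2.1}$$

**Definition.** At *level $r$*, the last $r$ vertices are *sinks*. Let $M_r$ be the principal submatrix of the Laplacian on the other vertices. Let $\Gamma_r$ be its cokernel, equipped with the pairing $\langle z,z'\rangle=z^TM_r^{-1}z'\bmod1$. If $M_r$ is singular, put $\Gamma_r=0$. Write $D_r=|\Gamma_r|\le n^n$, $\ell_r=\mathbb E\log D_r$, and $\mathfrak e_r$ for the exponent of $\Gamma_r$.

When $G$ is connected, $M_r$ is positive definite, the entries of $M_r^{-1}$ lie in $[0,n]$, and $\Gamma_1=S$. With probability $1-o(1)$, all nonzero Laplacian eigenvalues exceed $qn/2$. Then $\tau\geq n^{n/2+1}$ and $D_2\ge\tau/n\ge n^{n/2}$.

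Fix one representative of each isomorphism class of groups with pairing. Identify $\Gamma_r$ with its representative by an isomorphism chosen uniformly given $M_r$. Thus $\Gamma_r$, as a random variable, records only an isomorphism class. A *mark* is the image in $\Gamma_r$ of a random integer vector.

**Definition.** The *basis mark* $b_v$ is the image of the $v$-th basis vector. Let $(A_{av})$ be the adjacency matrix. For a sink $a$ and a set $U$ of non-sinks, put $x_a^U=\sum_{v\in U}A_{av}b_v$. When $U$ contains all the non-sinks, this is the *row mark* $x_a$. We label the sinks $1,\dots,r$ in order.

**Swapping symmetry.** Permuting the entries $A_{av}$ among the sinks $a$, separately for each non-sink $v$, preserves the law of $G$ and does not change $M_r$.

**Definition.** The *deficiency* of a tuple $\theta$ of $k$ marks is
$$\Delta(\theta)=k\ell_r-H(\theta\mid\Gamma_r).$$
Put $\Delta(\theta'\mid\theta)=\Delta(\theta,\theta')-\Delta(\theta)$. Let $\Delta_r(k)$ be the deficiency of $k$ distinct basis marks.

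The quantity $\Delta(\theta'\mid\theta)$ is the average relative entropy of $\theta'$, given $(\Gamma_r,\theta)$, with respect to the uniform measure. It is nonnegative and superadditive in $\theta'$. Conditioning on a further variable $\xi$ increases it, by at most $H(\xi)$. Basis marks are exchangeable, so $\Delta_r(k)$ is increasing and convex in $k$.

**Lemma 2.1.** *Outside a negligible event, every $\Gamma_r$ has rank at most $C\lambda$. Moreover, if $r\ge2C\lambda$, the first $\lceil C\lambda\rceil$ row marks generate $\Gamma_r$.*

*Proof.* Let $\alpha=\min(q,1-q)/2$. Outside a negligible event the following holds for all $t\ge C'\lambda$: each vertex $v\le n-t$ is adjacent to a proportion in $[\alpha,1-\alpha]$ of the last $t$ vertices.

Condition on $M_r$ and on the rows of some initial sinks, leaving at least $C'\lambda$ sinks. By swapping symmetry, the next row has independent entries with means in $[\alpha,1-\alpha]$. It therefore lies in a given subspace of $\mathbb F_p^{n-r}$ of codimension $j$ with probability at most $(1-\alpha)^j$.

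The matrix $M_{r-1}$ is obtained by bordering $M_r$ with the first such row. Its corank modulo $p$ drops by one if that row is outside the column space, and otherwise rises by at most one. At most $n^2$ primes divide $D_r$. Hence, outside a negligible event, every corank above $C''\lambda$ drops at the next step, as long as $r\ge C'\lambda$. The last $C'\lambda$ steps add at most $C'\lambda$. This bounds the rank.

Similarly, each row mark enlarges a proper subspace of $\Gamma_r/p\Gamma_r$ with probability at least $\alpha$. A Chernoff bound and a union bound over $p\mid D_r$ prove the second claim. ∎

### 2.2 Formulation of the entropy estimate

**Theorem 2.2 (Entropy estimate).** *Let $r\in\{1,2\}$. Then $\Delta_r(k)\le k^2\,\mathrm{plog}$ for $1\le k\le n^{1/3}$. Moreover, each of*
$$\ell_r-H(D_r),\qquad \mathbb E\log(D_r/\mathfrak e_r),\qquad\mathbb E\log d(D_r)$$
*is at most $\mathrm{plog}$.*

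The case $r=1$ contains Theorem 1.3. It also shows that $D_1$ has relative entropy at most $\mathrm{plog}$ with respect to the measure proportional to $1/m$ on $[1,n^n]$. By (2.1),
$$\mathbb P(p^2\mid\tau\text{ for some }p>P)\le\frac{\mathrm{plog}}{\log P}+o(1).\tag{2.2}$$

### 2.3 Proof of the main results, using §4 and §5

**Proposition 2.3 (Small primes).** *Fix $K\geq1$ and let $P=\exp(\lambda^K)$. Then $d_{TV}(S_{\le P},\mathfrak S_{\le P})\to0$.*

**Proposition 2.4 (Large primes).** *Let $P=\exp(\lambda^K)$, where $K$ is a sufficiently large absolute constant. Fix integers $a\ge1$ and $P_0\ge2$, and let $y>P$. Let $\pi_1$ and $\pi_2$ be the sets of prime divisors of $\tau$ in $(P_0,P]$ and $(P,y]$. Let $\pi^\circ$ contain each prime $p\in(P,y]$ with probability $1/p$, independently of everything else. Then*
$$d_{TV}\big((S/aS,\pi_1,\pi_2),(S/aS,\pi_1,\pi^\circ)\big)\le C\frac{\log y}{n\log n}+o(1).$$

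*Proof of Theorem 1.1.* Take $K$ large enough for Proposition 2.4, and so that (2.2) is $o(1)$. The case $y\le P$ follows from Proposition 2.3, so let $y>P$.

Let $\varepsilon>0$. By Proposition 2.3 and (1.1), we can fix $P_0$ and $a$ such that
$$S_{\le P}\cong S/aS\times\prod_{p\in\pi_1}\mathbb Z/p$$
with probability at least $1-\varepsilon-o(1)$. By (2.2), with probability $1-o(1)$ the rest of $S_{\le y}$ is $\prod_{p\in\pi_2}\mathbb Z/p$. By (1.1), the group $\prod_{P<p\le y}\mathfrak S_p$ is within $o(1)$ in total variation of $\prod_{p\in\pi^\circ}\mathbb Z/p$. The two propositions now give the stated bound with an extra error $2\varepsilon$, and $\varepsilon$ is arbitrary.

Conversely, suppose that $y\ge z=n^{\delta n}$ along a subsequence. The number of primes $p\in(\sqrt z,z]$ with $\mathfrak S_p\ne0$ is asymptotically Poisson with mean $\log2$. With probability bounded below it exceeds $2/\delta$, and then $|\mathfrak S_{\le y}|>n^n$. This is impossible for $S$. ∎

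*Proof of Corollary 1.2.* For (A), take $\log y=n\lambda/\log\lambda$. At most $\log\lambda$ prime factors of $\tau$ exceed $y$. In the model, the number of the others is a sum of independent indicators, with mean and variance $\lambda+O(\log\lambda)$. The central limit theorem applies.

For (B), take $y=n^{\delta n}$. By (1.1), the Borel–Cantelli lemma and Markov's inequality, $|\mathfrak S_{\le y}|\ge n^{n/2}$ has probability $O(\delta)+o(1)$. On the other hand, $\tau\ge n^{n/2}$ with probability $1-o(1)$. ∎

## 3 Proof of the entropy estimate

*Short Summary.* We show that $k$ row marks have smaller deficiency than $k$ basis marks, by a factor $1-c\lambda^{-3}$. We then pass between levels and iterate.

### 3.1 Replacing rows by basis marks

Throughout §3.1 and §3.2, the level $r\le n/4$ is fixed and $\Gamma=\Gamma_r$. Put $T=\lceil3\lambda\rceil$ and $b_I=(b_v)_{v\in I}$.

**Lemma 3.1.** *Let $\theta$ be a tuple of marks, $x$ a mark, and $2\le m\le w$. Let $I_1,\dots,I_T$ be disjoint sets of $w$ non-sinks. Suppose that for each $I=I_t$ there are marks $x^{(1)},\dots,x^{(m)}$ with the following properties.*

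1. *Each $x^{(j)}$ has the same joint law as $x$ with $\Gamma$, $\theta$ and the basis marks.*
2. *We have $x^{(j)}=x+\sum_{v\in I}\xi_{jv}b_v$ with $\xi_{jv}\in\{0,\pm1\}$. Outside a negligible event, the vectors $(1,\xi_j)\in\mathbb Z^{w+1}$ are linearly independent.*

*Then*
$$\Delta(x\mid\theta)\le\sum_{t=1}^Tm^{-t}\Delta(b_{I_t}\mid\theta,b_{I_1},\dots,b_{I_{t-1}})+C(w+\lambda^2).\tag{3.1}$$

*Proof.* Given $\xi$, the map $(x,b_I)\mapsto(x^{(j)})_j$ is a homomorphism $\Gamma^{w+1}\to\Gamma^m$. Its matrix has a nonzero $m\times m$ minor of size at most $m!$. By Lemma 2.1, its image has index at most $(m!)^{C\lambda}$. Conditioning on $\xi$ costs at most $mw\log3$. Superadditivity and data processing give
$$m\Delta(x\mid\theta)\le\Delta(x^{(1)},\dots,x^{(m)}\mid\theta)\le\Delta(b_I\mid\theta)+\Delta(x\mid\theta,b_I)+Cm(w+\lambda^2).$$
Apply this with $I_1$, then with $I_2$ and $(\theta,b_{I_1})$, and so on. The remainder is at most $m^{-T}n^2\le1$. ∎

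**Corollary 3.2.** *Let $k\le n^{1/3}$. Each of the following tuples has deficiency at most $\Delta_r(\lceil C\lambda^2\rceil k)+C\lambda^2k$.*

* *(a) The row marks $x_1,\dots,x_k$, if $k<r$.*
* *(b) For $r=2$, marks $x_1^{U_1},\dots,x_1^{U_k}$ with $|U_j|\ge n/4$, where each uses its own copy of the row, and the copies are independent given $M_2$.*

*Proof.* Apply Lemma 3.1 with $m=2$, $w=\lceil C\lambda\rceil$ and $x^{(1)}=x$. In (a), obtain $x^{(2)}$ by swapping with the last sink on $I$. In (b), resample the entries in $I$ given $M_2$. In both cases the two rows differ somewhere in $I$, outside a negligible event. By (3.1), we may replace one mark by $Tw$ new basis marks at a cost of $C\lambda^2$. Do this $k$ times. ∎

We will also need a replacement that does not increase the number of marks appreciably.

**Lemma 3.3.** *Let $1\ge p_0\ge\dots\ge p_{L-1}\ge0$ have sum at most $\mu$, and let $k\le n$. Put $F=3L\sqrt{k\lambda}$. Suppose that $0\le f(i,j)\le n^4$ is increasing in $i$, and that*
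$$f(i,j+1)-f(i,j)\le\sum_{l<L}p_l\big(f(i+l+1,j)-f(i+l,j)\big)+E$$
*whenever $j<k$ and $i\le\mu(k-j)+F$. Then $f(0,k)\le f(\lfloor\mu k+F\rfloor,0)+kE+1$.*

*Proof.* Let $N\in\{0,\dots,L\}$ satisfy $\mathbb P(N>l)=p_l$. The hypothesis says that $f(i,j+1)\le\mathbb Ef(i+N,j)+E$. Iterate from $(0,k)$ with independent copies of $N$. By Hoeffding's inequality, outside a negligible event the sum of the first $t$ copies is at most $\mu t+F$ for all $t\le k$. On that event, stop and use $f\le n^4$. ∎

Split the non-sinks into two nearly equal sets $V_1,V_2$. Put $X_a=x_a^{V_1}$ and $Y_a=x_a^{V_2}$, and call $(X_a,Y_a)$ a *pair*. By swapping symmetry, the $X_a$ and the $Y_a$ can be permuted separately.

**Corollary 3.4.** *If $k+\lambda^6\le r\le n/4$, then $k$ pairs have deficiency at most $\Delta_r(2k')+k\,\mathrm{plog}$, where*
$$k'\le(1+C\lambda^{-4})k+\sqrt k\,\mathrm{plog}.$$

*Proof.* Apply Lemma 3.1 to $X_a$, with $I_t\subset V_1$, $m=\lceil\lambda^5\rceil$ and $w=m+\lceil C\lambda\rceil$. Obtain the $x^{(j)}$ by swapping on $I$ with $m$ unused sinks. These sinks give an $m\times w$ Bernoulli matrix. Exposing its rows one at a time shows that it has rank less than $m$ with probability $O(e^{-c(w-m)})$. So condition 2 holds.

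Let $f(i,j)$ be the deficiency of $Y_1,\dots,Y_k$, together with $i$ basis marks in $V_1$ and $X_1,\dots,X_j$. Then (3.1) is the hypothesis of Lemma 3.3, with $L=Tw$ and $\mu=w/(m-1)$. This replaces the $X_a$ by $k'$ basis marks. Now replace the $Y_a$ in the same way, using $V_2$. ∎

### 3.2 The gain from sums of dilates

Put $J=\lceil\log_2n\rceil+2$, $K_0=\lceil C\lambda\rceil$ and $L_0=JK_0+1$.

**Lemma 3.5.** *Let $\theta$ consist of row marks and pairs, and suppose that at least $2L_0$ sinks are unused by $\theta$. For unused sinks, put*
$$u=\tfrac12\big(\Delta(X\mid\theta)+\Delta(Y\mid\theta)\big),\qquad \iota=\Delta(L_0\text{ pairs}\mid\theta)-2L_0u.$$
*Then, with $\gamma_0=c\lambda^{-3}$,*
$$\Delta(X+Y\mid\theta)\le(1-\gamma_0)u+2\iota+1.$$

*Proof.* All entropies in this proof are conditional on $(\Gamma,\theta)$. A *form* is an integer combination of the $2L_0$ marks in the $L_0$ pairs. The number $\iota\ge0$ is the total correlation of these marks. Hence forms in disjoint sets of marks have joint entropy at least the sum of their entropies minus $\iota$.

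Put $h=\ell_r-u$, $\ \eta(F)=H(F)-h$ and $\kappa=\eta(X+Y)+2\iota$. We have $H(X+Y)\ge\max(H(X),H(Y))-\iota$. It follows that $\kappa\ge\iota$, that $\eta(X+Y)\le\kappa$, and that $|\eta(Z)|\le\kappa$ for each single mark $Z$.

*Two inequalities.* Let $Z$ be a single mark, let $F,F'$ be forms not involving $Z$, and let $j\in\mathbb Z$. Each of the tuples $(F+jZ,F'+Z)$ and $(F,F')$ determines $F-jF'$. Together they determine $(F,F',Z)$. Submodularity gives
$$\eta(F-jF')\le\eta(F+jZ)+\eta(F'+Z)+2\kappa.\tag{3.2}$$
If $F$ and $F'$ involve disjoint sets of marks, the same argument with $(F+Z,F')$ and $(F,F'+Z)$ gives
$$\eta(F+F'+Z)\le\eta(F+Z)+\eta(F'+Z)+2\kappa.\tag{3.3}$$

*Dilates.* Taking $Z=X$ in these inequalities gives $\eta(X+Y+Y')\le4\kappa$ and $\eta(Y'-Y)\le4\kappa$. Now apply (3.2) with $Z=Y'$, $F=X+Y$, $F'=-Y$ and $j=1$. We obtain $\eta(X+2Y)\le10\kappa$. Symmetrically, $\eta(Y+2X)\le10\kappa$.

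Label the pairs $0,\dots,L_0-1$. Let $Z,Z'$ be marks other than $X_0$, one of each type, and let $j'\in\{1,2\}$. By (3.2),
$$\eta(X_0-jj'Z')\le\eta(X_0+jZ)+12\kappa.$$
Starting from $X_0+Y$ and using at most $t+1$ such steps, we find that $\eta(X_0+2^tY_a)$ and $\eta(X_0-2^tX_a)$ are $O((t+1)\kappa)$ for $a\ge1$.

Let $t(a)$ take each value in $\{0,\dots,J-1\}$ exactly $K_0$ times, and put
$$W=X_0+\sum_{a\ge1}2^{t(a)}(Y_a-X_a).$$
Repeated use of (3.3), with $Z=X_0$, gives
$$\eta(W)\le C\lambda^3\kappa.\tag{3.4}$$

*The mark $W$ is nearly uniform.* Give each sink $a\ge1$ occurring in $W$ its own unused partner $a'$. Condition on $M_r$, on the identification of $\Gamma$, on all other rows, and on the sums $A_{av}+A_{a'v}$. Where this sum is $1$, the entries $A_{av}$ are independent fair bits. Outside a negligible event, for every $v$ and $t$ this happens for at least $cK_0$ of the sinks with $t(a)=t$.

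Characters of $\Gamma$ correspond to vectors $\beta\in(\mathbb R/\mathbb Z)^{n-r}$ with $M_r\beta=0$. Call $v$ *large* if $\|\beta_v\|\ge1/(8n)$. For large $v$, some $t<J$ has $\|2^t\beta_v\|\ge1/4$. So each large $v$ contributes a factor at most $2^{-cK_0/2}\le n^{-10}$ to the Fourier coefficient of $W$ at $\beta$.

The rows of $M_r$ have $\ell^1$ norm less than $2n$. Two characters that differ by less than $1/(2n)$ in every coordinate are therefore equal. Consequently at most $(4n)^{|U|}$ characters have a given set $U$ of large coordinates. The Fourier coefficients of $W$ thus have total absolute value at most $(1+4n^{-9})^n\le2$. Hence $H(W)\ge\ell_r-O(1)$.

With (3.4), this gives $u\le C\lambda^3\kappa+O(1)$. Since $\kappa=u-\Delta(X+Y\mid\theta)+2\iota$, the lemma follows. ∎

**Proposition 3.6.** *There is an absolute $C_1\geq10$ such that the following holds with $\gamma=\gamma_0/4$. If $k\ge\lambda^{C_1}$ and $k+\lambda^{C_1}\sqrt k\le r\le n/4$, then*
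$$\Delta(x_1,\dots,x_k)\le(1-\gamma)\Delta_r(k)+k\,\mathrm{plog}.$$

*Proof.* Let $\theta$ be as in Lemma 3.5, and let $\theta_l$ be $\theta$ together with $l$ more pairs. Write $u_l,\iota_l$ for the corresponding quantities. The chain rule and swapping symmetry give
$$\iota_l\le2L_0(u_{l+L_0}-u_l),\qquad 2u_l\le\Delta(\text{one pair}\mid\theta_l).$$
For a new row mark $x$, we therefore have
$$\Delta(x\mid\theta)\le\Delta(x\mid\theta_l)\le(1-\gamma_0)u_l+4L_0(u_{l+L_0}-u_l)+1.$$
Put $z=1-\gamma_0/(16L_0^2)$ and $L=\lceil5\lambda/(1-z)\rceil$. Then $L\le\mathrm{plog}$, $z^L\le n^{-5}$, and $4L_0(z^{-L_0}-1)\le\gamma_0/2$. Multiply the last display by $(1-z)z^l$ and sum over $l<L$. Shifting the index in the terms $u_{l+L_0}$, we obtain
$$\Delta(x\mid\theta)\le\frac{1-\gamma_0/2}{2}\sum_{l<L}(1-z)z^l\,\Delta(\text{one pair}\mid\theta_l)+O(1).$$

Let $f(i,j)$ be the deficiency of $i$ pairs and $j$ row marks, all from distinct sinks. Apply Lemma 3.3 with $\mu=(1-\gamma_0/2)/2$. At most $k+\sqrt k\,\mathrm{plog}\le r$ sinks are ever needed. This replaces the $k$ row marks by $\mu k+\sqrt k\,\mathrm{plog}$ pairs. Corollary 3.4 replaces these by at most $(1-\gamma)k$ basis marks, if $C_1$ is large. Convexity of $\Delta_r$ finishes the proof. ∎

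### 3.3 Releasing sinks

We must also keep track of the entropy of the group itself. With automorphisms required to preserve the pairing, put
$$\Theta_r=\ell_r-H(\Gamma_r)+\mathbb E\log|\mathrm{Aut}\,\Gamma_r|.$$
The Gibbs inequality, (1.2) and Mertens' theorem give
$$\Theta_r\ge-\log\sum_{|\Gamma|\le n^n}\frac1{|\Gamma||\mathrm{Aut}\,\Gamma|}\ge-C\lambda.\tag{3.5}$$

**Lemma 3.7.** *Let $r\geq1$, $k\ge\lambda^2$ and $r+k\le n/4$. Let $x_1,\dots,x_k$ be the first $k$ row marks at level $r+k$. Then*
$$\Theta_r+\Delta_r(k)\le\Theta_{r+k}+\Delta(x_1,\dots,x_k)+Ck^2\lambda.$$

*Proof.* Let $\Sigma$ be the $k\times k$ Schur complement of $M_{r+k}$ in $M_r$. The matrix of pairings of the $x_a$ is $-\Sigma\bmod1$. At level $r$, the $k$ released vertices give basis marks whose matrix of pairings is $\Sigma^{-1}\bmod1$.

The quotients of $\Gamma_{r+k}$ and $\Gamma_r$ by these two tuples have the same presentation. By Lemma 2.1, both tuples therefore generate, outside a negligible event.

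For a generating tuple, the matrix of pairings determines the marked group up to isomorphism, and automorphisms act freely on the tuple. It follows that
$$\Theta_{r+k}+\Delta(x_1,\dots,x_k)=(k+1)\ell_{r+k}-H(\Sigma\bmod1)+O(1),$$
$$\Theta_r+\Delta_r(k)=(k+1)\ell_r-H(\Sigma^{-1}\bmod1)+O(1).$$
Both $\Sigma$ and $\Sigma^{-1}$ are positive definite, with entries at most $n$ in absolute value. Hence $|\ell_r-\ell_{r+k}|\le k\lambda+O(1)$, and
$$H(\Sigma\bmod1)\le H(\Sigma^{-1})\le H(\Sigma^{-1}\bmod1)+Ck^2\lambda.\qquad∎$$

### 3.4 One mark controls the group

**Lemma 3.8.** *Let $\Gamma$ be a fixed group with pairing, of order at most $n^n$ and exponent $\mathfrak e$. Let $z\in\Gamma$ have relative entropy $\delta$ with respect to the uniform measure. Then*
$$H(\langle z,z\rangle)\ge\log\frac{\mathfrak e}{2d(\mathfrak e)}-2\delta,\qquad\mathbb E\log\frac{\mathfrak e}{\mathrm{ord}\langle z,z\rangle}\le C\lambda(\delta+\lambda).$$

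*Proof.* Let $z_1,z_2$ be independent and uniform, and put $w=z_1-z_2$. Then
$$\langle z_1,z_1\rangle-\langle z_2,z_2\rangle=\langle w,w\rangle+2\langle w,z_2\rangle.$$
This vanishes with probability at most $\mathbb E[1/\mathrm{ord}(2w)]\le2d(\mathfrak e)/\mathfrak e$. So the law $\pi$ of $\langle z_1,z_1\rangle$ satisfies $\sum\pi^2\le2d(\mathfrak e)/\mathfrak e$. The law $\nu$ of $\langle z,z\rangle$ has $KL(\nu\|\pi)\le\delta$. By (2.1),
$$H(\nu)=-KL(\nu\|\pi)-\mathbb E_\nu\log\pi\ge-2\delta-\log\textstyle\sum\pi^2.$$

For the second bound, let $p^a$ exactly divide $\mathfrak e$. By polarization, the $p$-part contains an element $w$ such that $\langle w,w\rangle$ has order $p^a$, or order at least $2^{a-1}$ if $p=2$. On each coset of $\langle w\rangle$ in the $p$-part, $p^a\langle z,z\rangle$ is a quadratic polynomial $\alpha t^2+\beta t+\beta'$ modulo $p^a$. Here we may take $\gcd(\alpha,p^2)\le2$.

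If $t$ and $t_0$ are roots modulo $p^j$, then $p^{\lceil j/2\rceil}$ divides $t-t_0$ or $\alpha(t+t_0)+\beta$. Hence $p^j$ divides $R=\mathfrak e/\mathrm{ord}\langle z_1,z_1\rangle$ with probability at most $3p^{-\lceil j/2\rceil}$. Different primes are independent, and at most $n^2$ primes divide $\mathfrak e$. So
$$\mathbb ER^{1/\lambda}\le\prod_{p\mid\mathfrak e}(1+Cp^{2/\lambda-1})\le\lambda^C.$$
Now apply (2.1). ∎

**Lemma 3.9.** *For $1\le r\le n/4$, each of $\Theta_r$, $\ \ell_r-H(D_r)$, $\ \mathbb E\log(D_r/\mathfrak e_r)$ and $\mathbb E\log d(D_r)$ is at most $C\lambda^3(\Delta_r(1)+\lambda)$.*

*Proof.* Drop the subscript $r$, and put $\delta=\Delta_r(1)+\lambda$. Use superscripts $0$ and $1$ for the graph conditioned on the edge $\{1,n\}$ being absent or present. Couple the two graphs so that they agree elsewhere. Under either conditioning, $b_1$ has deficiency $O(\delta)$.

Let $t=((M^0)^{-1})_{11}$. Then
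$$D^1=(1+t)D^0,\qquad((M^1)^{-1})_{11}=t/(1+t).\tag{3.6}$$
So the orders $o^0$ and $o^1$ of $\langle b_1,b_1\rangle$ in $\Gamma^0$ and $\Gamma^1$ are coprime.

Let $\mathfrak f$ denote the second largest invariant factor. The groups $\Gamma^0/\langle b_1\rangle$ and $\Gamma^1/\langle b_1\rangle$ coincide, and their exponent is divisible by both $\mathfrak f^0$ and $\mathfrak f^1$. Hence each $\mathfrak f^i$ divides $\gcd(\mathfrak e^0,\mathfrak e^1)$, which divides $(\mathfrak e^0/o^0)(\mathfrak e^1/o^1)$. Lemmas 3.8 and 2.1 now give
$$\mathbb E\log\mathfrak f\le C\lambda\delta,\qquad\mathbb E\log(D/\mathfrak e)\le C\lambda^2\delta.$$

By (3.6), the value of $D^{1-i}$ together with $\Gamma^i$ determines $\langle b_1,b_1\rangle$ in $\Gamma^i$. Also $H(D)\ge(1-q)H(D^0)+qH(D^1)$. The first part of Lemma 3.8 therefore gives
$$\ell-H(D)\le C\lambda^2\delta+C\,\mathbb E\log d(D).$$
For fixed $j$, the Gibbs inequality gives
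$$j\,\mathbb E\log d(D)\le\ell-H(D)+\log\sum_{m\le n^n}\frac{d(m)^j}{m}\le\ell-H(D)+O_j(\lambda).$$
Taking $j$ large bounds both $\ell-H(D)$ and $\mathbb E\log d(D)$ by $C\lambda^2\delta$.

Finally, write $\Gamma=\langle z\rangle\oplus\Gamma'$, where $z$ has order $\mathfrak e$ and $\mathfrak f\Gamma'=0$. Let $\rho$ be the rank of $\Gamma$. An automorphism sends the generators of $\Gamma'$ into $\Gamma[\mathfrak f]$, and sends $z$ to $tz+z'$ with $z'\in\Gamma'$. Since the pairing is perfect, $\mathfrak f\langle z,z\rangle$ has order $\mathfrak e/\mathfrak f$. Thus $t^2\equiv1\pmod{\mathfrak e/\mathfrak f}$, and
$$|\mathrm{Aut}\,\Gamma|\le2d(D)\,\mathfrak f^{\rho^2+1}.$$
Since $H(\Gamma)\ge H(D)$, this bounds $\Theta_r$. ∎

### 3.5 Proof of Theorem 2.2

Let $\lambda^{C_1}\le s\le\sqrt n$, and put $T_r=\Theta_r+\Delta_r(s)$. Convexity gives $\Delta_r(1)\le\Delta_r(s)/s$. By Lemma 3.9, $T_r\le2\Delta_r(s)+C\lambda^4$.

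For $\lambda^{C_1}\sqrt s\le r\le n/5$, Lemma 3.7 and Proposition 3.6 give
$$T_r\le T_{r+s}-\gamma\Delta_{r+s}(s)+s^2\,\mathrm{plog}\le(1-\gamma/2)T_{r+s}+s^2\,\mathrm{plog}.$$
Iterate this $\lceil\lambda^5\rceil$ times, and use the trivial bound $O(n^4)$ at the last level. We obtain
$$T_r\le s^2\,\mathrm{plog}\qquad(\lambda^{C_1}\sqrt s\le r\le\sqrt n).$$

Now let $r\in\{1,2\}$ and $\lambda^{2C_1+3}\le k\le n^{1/3}$. Take $s=\lceil C\lambda^2\rceil k$. Lemma 3.7 and Corollary 3.2(a) give
$$\Theta_r+\Delta_r(k)\le T_{r+k}+Ck^2\lambda\le k^2\,\mathrm{plog}.$$
By (3.5), $\Delta_r(k)\le k^2\,\mathrm{plog}$. Smaller $k$ follow by monotonicity. The remaining assertions follow from Lemma 3.9. ∎

## 4 Small primes

*Short Summary.* We compute the moments of $S$ for all target groups of order at most $\exp(n^{1/5})$, with a uniform exponential error. Inclusion–exclusion then gives Proposition 2.3. Here $S$ is the actual cokernel, even when it is infinite.

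### 4.1 A uniform moment estimate

**Proposition 4.1.** *If $A$ is an abelian group of order $N\le\exp(n^{1/5})$, then*
$$\mathbb E\,\#\mathrm{Sur}(S,A)=|\wedge^2A|+O(e^{-cn}).$$

Let $E=A\times\mathrm{Hom}(A,\mathbb R/\mathbb Z)$, and put $Q(v,w)=w(v)$. The associated bilinear form $b(u,u')=Q(u+u')-Q(u)-Q(u')$ is perfect.

A *Lagrangian* is a subgroup $W$ of order $N$ on which $Q$ vanishes. It satisfies $W=W^\perp$. It is specified by its projection $H\le A$ and an alternating form on $H$. So there are $\sum_{H\le A}|\wedge^2H|$ Lagrangians.

We will use the following fact: a nontrivial character of a finite abelian group sends at most half of the group into any open arc of length $1/5$.

**Lemma 4.2.** *There is an absolute $\beta>0$ with the following property. Call $(u,u')$ bad if $\|Q(u-u')\|>\beta$. Suppose that $U\subset E$ has $|U|\ge(1-\beta)N$ and contains at most $\beta|U|^2$ bad ordered pairs. Then all but $N/10$ elements of $U$ lie in one coset of a Lagrangian.*

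*Proof.* Here $o(1)$ refers to $\beta\to0$, and "most" means a proportion $1-o(1)$. After translating, we may assume that $\|Q(u)\|\le\beta$ for most $u\in U$. Then $\|b(u,u')\|\le3\beta$ for most pairs in $U$. So there is a set $U'$, containing most of $U$, such that each $u\in U'$ has $\|b(u,u')\|\le3\beta$ for most $u'\in U$.

For $w\in U'-U'$, it follows that
$$\Big|\sum_{u\in U}\mathrm e(b(w,u))\Big|\ge(1-o(1))|U|.$$
Parseval's identity gives $|U'-U'|\le(1+o(1))N^2/|U|$. Hence $U$, $U'$ and $U'-U'$ all have size $(1+o(1))N$. A set with $|U'-U'|<\frac32|U'|$ has a subgroup as its difference set, by Kneser's theorem. So $W=U'-U'$ is a subgroup, and $U'$ fills most of one coset.

Therefore $\|Q\|\le\beta$ on most of $W$. For most $w\in W$, the character $b(w,\cdot)$ is then small on most of $W$, and so it is trivial on $W$. Thus $b$ vanishes on $W$. Now $Q$ is a character of $W$, and it too is trivial. Since $W\subset W^\perp$, the order of $W$ divides $N$. Hence $|W|=N$. ∎

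*Proof of Proposition 4.1.* The kernel of the Laplacian on $A^n$ has $N\cdot\#\mathrm{Hom}(S,A)$ elements. Fourier inversion gives
$$\mathbb E\,\#\mathrm{Hom}(S,A)=N^{-n-1}\sum_{u\in E^n}\prod_{i<j}\phi(Q(u_i-u_j)),\qquad\phi(t)=1-q+q\,\mathrm e(t).\tag{4.1}$$
We have $|\phi(t)|\le\exp(-c\|t\|^2)$. Put $\Lambda=\log(eN)$. The group $E$ has $e^{O(\Lambda^2)}$ subgroups.

Sequences contained in a Lagrangian coset have weight $1$. Each Lagrangian has $N$ cosets, and two distinct Lagrangian cosets share at most $N/2$ points. So these sequences contribute $\sum_{H\le A}|\wedge^2H|+O(e^{-cn})$ to (4.1). We show that all other sequences have total absolute weight $O(e^{-cn}N^n)$.

Sequences with more than $Cn\Lambda$ bad pairs of indices have weight at most $e^{-3n\Lambda}$, and may be ignored. In any other sequence, discard the $O(\Lambda\sqrt n)$ indices that lie in more than $\sqrt n$ bad pairs.

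Start with $U=E$. While $|U|\ge(1-\beta)N$ and $U$ contains more than $\beta|U|^2$ bad pairs, choose $u\in U$ with the most bad partners in $U$. Break ties by a fixed order. If $u=u_i$ for an index $i$ that was not discarded, record $u$ and delete its bad partners from $U$. Otherwise delete $u$.

Each recorded element shrinks $U$ by a factor $1-\beta$. So $O(\Lambda)$ elements are recorded, and they determine the final set $U$. All but $O(\Lambda\sqrt n)$ entries of the sequence lie in $U$. The number of choices for $U$, for the exceptional indices and for their entries is $e^{o(n)}$.

If $|U|<(1-\beta)N$, we have at most $e^{o(n)}(1-\beta)^nN^n$ sequences, as required. Otherwise Lemma 4.2 gives a Lagrangian coset $W'$ with $|U\setminus W'|\le N/10$. For $x\notin W'$, the set
$$W_x=\{w\in W':\|Q(x-w)\|<1/10\}$$
has at most $N/2$ elements. Indeed, $Q(x-w)$ is a constant plus a nontrivial character as $w$ ranges over $W'$. There are two cases.

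* Suppose that, for some $x\notin W'$, fewer than $n/100$ entries lie in $W'\setminus W_x$. The other non-exceptional entries lie in a set of size at most $0.6N$. There are at most $e^{o(n)}\binom n{\lceil n/100\rceil}0.6^{0.99n}N^n=O(e^{-cn}N^n)$ such sequences.
* Otherwise, every entry outside $W'$ contributes a factor $e^{-cn}$ to the weight. There is at least one such entry. The total weight is at most $e^{o(n)}N^n\big((1+Ne^{-cn})^n-1\big)=O(e^{-c'n}N^n)$.

Thus $\mathbb E\,\#\mathrm{Hom}(S,A)=\sum_{H\le A}|\wedge^2H|+O(e^{-cn})$. Apply Möbius inversion on the lattice of subgroups of $A$. Its coefficients are bounded by the number of chains, which is $e^{O(\Lambda^3)}=e^{o(n)}$. ∎

### 4.2 Proof of Proposition 2.3

Let $\mathcal G$ be a finitely generated abelian group. Let $B$ be a finite abelian group whose order has no prime factor above $P$. To each subgroup $\mathcal K\le\mathcal G$ with $\mathcal G/\mathcal K\cong B$, attach the list
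$$\big(p^i:\ p\le P,\ 0\le i<\dim\mathcal K/p\mathcal K\big).$$
Let $\sigma_j(\mathcal K)$ be the $j$-th elementary symmetric function of this list. Put $N_j(\mathcal G,B)=\sum_{\mathcal K}\sigma_j(\mathcal K)$.

Exactly one $\mathcal K$ has an empty list if $\mathcal G$ is finite and $\mathcal G_{\le P}\cong B$. Otherwise none does. A nonempty list contains $1$, so its alternating sum $\sum_{j\le J}(-1)^j\sigma_j$ telescopes and is at most $\sigma_{J+1}$ in absolute value. Hence
$$\Big|\mathbf 1[\mathcal G\text{ finite},\ \mathcal G_{\le P}\cong B]-\sum_{j\le J}(-1)^jN_j(\mathcal G,B)\Big|\le N_{J+1}(\mathcal G,B).\tag{4.2}$$

By the Gaussian binomial theorem, the $j$-th elementary symmetric function of the $p$-part of the list equals $p^{\binom j2}$ times the number of subgroups of $\mathcal K$ with quotient $(\mathbb Z/p)^j$. So $N_j$ is a combination of the numbers $\#\mathrm{Sur}(\mathcal G,A)$ with $|A|\le|B|P^j$. Its coefficients sum to at most $\exp(\log^{O(1)}(|B|P^{j+1}))$.

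Let $\varepsilon>0$ and $J=\lceil\lambda\rceil$. Fix $P_0$ and a finite list of groups $B_0$ supported on primes up to $P_0$. Let $\mathcal F$ be the family of groups $B_0\times\mathbb Z/m$, where $m$ is a product of at most $J$ distinct primes in $(P_0,P]$. By (1.1), we can arrange that $\mathbb P(\mathfrak S_{\le P}\in\mathcal F)\ge1-\varepsilon-o(1)$.

All the groups involved have order $\exp(\lambda^{O_K(1)})$, and $|\mathcal F|$ obeys the same bound. Proposition 4.1, (1.3) and (4.2) therefore give
$$\sum_{B\in\mathcal F}\big|\mathbb P(S_{\le P}\cong B)-\mathbb P(\mathfrak S_{\le P}\cong B)\big|\le2\sum_{B\in\mathcal F}\mathbb EN_{J+1}(\mathfrak S_{\le P},B)+o(1).\tag{4.3}$$

It remains to bound the right side. The series $\sum_j(3/2)^j\,\mathbb EN_j(\mathfrak S_{\le P},B)$ factors as $\prod_{p\le P}F_p(B_p)$. For a $p$-group $B$ of rank $r$, counting extensions and using (1.3) gives
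$$F_p(B)=\sum_{j\ge0}\frac{(3/2)^j\,p^{\binom j2}}{|\mathrm{Aut}\,B|\,|GL_j(\mathbb F_p)|}\ \operatorname*{avg}_{\xi}|\wedge^2A_\xi|.$$
Here $A_\xi$ is the extension of $B$ by $(\mathbb Z/p)^j$ with class
$$\xi\in\mathrm{Ext}(B,(\mathbb Z/p)^j)\cong\mathrm{Hom}(B[p],(\mathbb Z/p)^j).$$

The proportion of $\xi$ of rank $t$ is at most $4p^{-(j-t)(r-t)}$. For such $\xi$, the group $A_\xi$ has rank $j+r-t$, and $pA_\xi$ is a quotient of $B$. Hence
$$|\wedge^2A_\xi|=p^{\binom{j+r-t}2}|\wedge^2(pA_\xi)|\le p^{\binom{j+r-t}2}|\wedge^2B|.$$
The average over $\xi$ is therefore at most $4(r+1)p^{\binom j2+\binom r2}|\wedge^2B|$.

Since $|GL_j(\mathbb F_p)|\ge p^{j^2}/4$, the series $F_p(B)$ converges, being dominated by a geometric series of ratio $3/(2p)$. Moreover, $F_p(0)=1+O(1/p)$ and $F_p(\mathbb Z/p)=O(1/p)$. The right side of (4.3) is thus $O_\varepsilon\big((2/3)^J(\log P)^C\big)+o(1)=o(1)$. Since $\varepsilon$ is arbitrary, Proposition 2.3 follows. ∎

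## 5 Large primes

*Short Summary.* We resample the row of one vertex in three parts, with $k$ choices for each part. This gives $k^3$ values of $\tau$, but costs only $k^2\,\mathrm{plog}$ in deficiency. For uniform marks, these values have the predicted divisors except with probability about $\exp(-k^3/\lambda^2)$. Comparing the two exponents proves Proposition 2.4.

### 5.1 Resampling

We work at level $2$, and drop the subscript. Call $\Gamma$ *good* if it has rank at most $C\lambda$, and
$$D\ge n^{n/2},\qquad (D/\mathfrak e)\,d(D)\le e^{\sqrt n}.$$
By §2.1 and Theorem 2.2, this has probability $1-o(1)$.

Let $x\in\{0,1\}^{n-2}$ be the row of vertex $n-1$, and let $z$ be its mark. Then
$$\tau=D\big(|x|+A_{n-1,n}-x^TM^{-1}x\big).\tag{5.1}$$
In particular, $\gcd(\tau,D)=D/\mathrm{ord}\langle z,z\rangle$. By Theorem 2.2, Corollary 3.2 and Lemma 3.8, its logarithm has expectation at most $\mathrm{plog}$. So, for large $K$, with probability $1-o(1)$ no prime in $\pi_2$ divides $D$.

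Split the non-sinks into three nearly equal sets. Given $M$, take $k$ independent copies of the restriction of $x$ to each set, where $\lambda\le k\le\mathrm{plog}$. Each $\mathbf c\in[k]^3$ selects one copy from each set. This gives a graph with the law of $G$, a group $S_{\mathbf c}$, and a number $\tau_{\mathbf c}$.

Let $\Xi$ record the following data:

* the entry $A_{n-1,n}$, and the weights of the $3k$ vectors;
* the integer parts of all their products $x^TM^{-1}x'$;
* for each prime power $p^j$ exactly dividing $a$, a Schur complement modulo $p^j$, defined next.

Border $M$ by the $3k$ vectors, with a zero corner, and eliminate a maximal submatrix of $M$ that is invertible modulo $p$. The remaining matrix has size $O(k)$, by Lemma 2.1. Thus $\Xi$ determines every $S_{\mathbf c}/aS_{\mathbf c}$, and $H(\Xi)=O_a(k^2\lambda)$.

By Corollary 3.2(b) and Theorem 2.2, the $3k$ marks have deficiency at most $k^2\lambda^{C_2}$ given $\Xi$, for an absolute $C_2$. We set $k=\lceil\lambda^{C_2+3}\rceil$, and take $K$ so large that $\log P\ge10k^3$.

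Given $(\Gamma,\Xi)$, formula (5.1) expresses $\tau_{\mathbf c}$ in terms of the three selected marks:
$$\tau(z_1,z_2,z_3)=\tau_0-D\sum_{i,j=1}^3\{\langle z_i,z_j\rangle\}.\tag{5.2}$$
Here $\tau_0\in D\mathbb Z$ depends on $\Gamma$, $\Xi$ and $\mathbf c$, and braces denote fractional parts. In §5.2 and §5.3 we fix a good $\Gamma$, together with $\Xi$ and $\mathbf c$. We use (5.2) to define $\tau$ for *independent uniform* marks.

### 5.2 Equidistribution on a cube

Take independent uniform $z_i^0,z_i^1\in\Gamma$ for $i=1,2,3$. For $\epsilon\in\{0,1\}^3$, put $\tau^\epsilon=\tau(z_1^{\epsilon_1},z_2^{\epsilon_2},z_3^{\epsilon_3})$. Note that $\sum_\epsilon(-1)^{|\epsilon|}\tau^\epsilon=0$.

**Lemma 5.1.** *Let $N\le D^{1/100}$ be odd and coprime to $D$, and let $\beta_\epsilon\in\frac1N\mathbb Z/\mathbb Z$. Suppose that $(-1)^{|\epsilon|}\beta_\epsilon$ is not constant. Then, for any functions $f_i^j$ bounded by $1$,*
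$$\mathbb E\,\mathrm e\Big(\sum_\epsilon\beta_\epsilon\tau^\epsilon\Big)\prod_{i,j}f_i^j(z_i^j)=O(D^{-1/9}).$$

*Proof.* Some adjacent $\epsilon,\epsilon'$ have $\beta=-2(\beta_\epsilon+\beta_{\epsilon'})\ne0$. Let $z,z'$ be the two marks they share, and fix the other four. It suffices to bound
$$\mathbb E\,f(z)f'(z')\,\mathrm e(\beta D\{\langle z,z'\rangle\})$$
for functions $f,f'$ bounded by $1$.

Expand the exponential as $\sum_{h\bmod D}c_h\,\mathrm e(h\langle z,z'\rangle)$. Then
$$|c_h|\le\min\big(1,(D\|\beta-h/D\|)^{-1}\big),\qquad\sum_h|c_h|=O(\log D).$$
Put $t=\mathfrak e/\gcd(h,\mathfrak e)$. By Cauchy–Schwarz, the term indexed by $h$ is at most $|c_h|\,|h\Gamma|^{-1/2}\le|c_h|\,t^{-1/2}$. The terms with $t>D^{1/4}$ contribute $O(D^{-1/8}\log D)$.

Let $g=D/\mathfrak e$. For the other terms, $h/D$ has denominator dividing $tg$, which divides $D$. Since $N$ is coprime to $D$, we have $\|\beta-h/D\|\ge1/(Ntg)$. There are at most $gD^{1/2}$ such $h$, and they contribute at most $Ng^2D^{-1/4}$. ∎

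Let $m_0$ be the product of the primes in $(P_0,P]$ that divide $D$. Since $\Gamma$ is good, the subgroup $m_0\Gamma$ has index $D^{o(1)}$. For $p\mid m_0$, formula (5.2) shows that $\tau\bmod p$ depends only on the classes of the marks modulo $m_0\Gamma$.

Put $Y=n^{n/10^4}\le D^{1/5000}$. Call a function of $(z_1,z_2,z_3)$ *short* if it is a combination, with coefficients of total absolute value at most $Y^5$, of functions
$$\mathbf 1[z_1,z_2,z_3\text{ lie in given cosets of }m_0\Gamma]\ \mathrm e(\beta\tau).$$
Here each $\beta$ must have an odd squarefree denominator, at most $Y^5$ and coprime to $D$.

Consider a product of short functions, one at each vertex of the cube. By Lemma 5.1, its expectation can be computed, with error $O(D^{-1/10})$, in the following *ideal model*:

* the cosets of the six marks are independent and uniform;
* for each odd $p\nmid D$, the vector $(\tau^\epsilon\bmod p)_\epsilon$ is uniform on the hyperplane $\sum(-1)^{|\epsilon|}\tau^\epsilon=0$;
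* these vectors are independent of each other and of the cosets.

### 5.3 A sieve minorant

Put $u=\log Y/\log y$. We may assume that $u$ exceeds a large constant, since otherwise Proposition 2.4 is trivial. Let $F(B,\pi_1,\pi_2)\in\{0,1\}$ be a test function, and let $\bar F(B,\pi_1)=\mathbb E\,F(B,\pi_1,\pi^\circ)$. We fix $B=S_{\mathbf c}/aS_{\mathbf c}$ and suppress it.

Let $\mathcal P$ be the set of primes in $(P,y]$ that do not divide $D$. Identify a subset of $\mathcal P$ with its product. Let $\pi_1$ and $\pi'$ be the sets of primes dividing (5.2) in $(P_0,P]$ and in $\mathcal P$.

We use the fundamental lemma of the sieve [IK, Lemma 6.3] in the following form. There are weights $|w_d|\le1$, supported on $d\le Y$, with $w_1=1$ and $\sum_{d\mid m}w_d\le0$ for $m>1$. For every set $\mathcal Q$ of primes up to $y$, they satisfy
$$\sum_{d\subset\mathcal Q}\frac{w_d}d=(1+O(e^{-u}))\prod_{p\in\mathcal Q}(1-1/p).$$
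It follows that
$$F(\pi_1,\pi')\ge\sum_{\substack{m\subset\mathcal P\\ m\le Y}}F(\pi_1,m)\sum_{d\subset\mathcal P\setminus m}w_d\,\mathbf 1_{md\mid\tau}=\sum_{\substack{d\subset\mathcal P\\ d\le Y^2}}\alpha_d(\pi_1)\,\psi_d(\tau),\tag{5.3}$$
where $\psi_d(\tau)=\prod_{p\mid d}(\mathbf 1_{p\mid\tau}-1/p)$. Expanding each indicator in the $\psi_d$ gives
$$|\alpha_d|\le2^{\omega(d)}\prod_{p\le y}(1+2/p)\le2^{\omega(d)}n^C.$$

The constant term $\alpha_1$ is the mean of the minorant when the primes of $\mathcal P$ divide $\tau$ independently with probabilities $1/p$. It lies in $[0,1]$. By Markov's inequality, $\prod_{p\in\pi^\circ}p>Y$ has probability $O(1/u)$. Also, $\pi^\circ\not\subset\mathcal P$ has probability at most $n^2/P$. Hence
$$\alpha_1(\pi_1)\ge\bar F(\pi_1)-C/u-o(1).\tag{5.4}$$
Define $\Phi=F(\pi_1,\pi')-\alpha_1(\pi_1)\in[-1,1]$.

**Lemma 5.2.** *For any functions $f_{12},f_{13},f_{23}$ with values in $[0,1]$,*
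$$\mathbb E\,\Phi\cdot f_{12}(z_1,z_2)f_{13}(z_1,z_3)f_{23}(z_2,z_3)\ge-P^{-1/2}.$$

*Proof.* Let $\mathcal M$ be the set of primes in $(P_0,P]$ that do not divide $D$. Let $\omega'$ be the number of them that divide $\tau$. Given the cosets of the marks, Möbius inversion writes
$$\alpha_d(\pi_1)=\sum_{m\subset\mathcal M}\alpha_{d,m}\mathbf 1_{m\mid\tau},\qquad|\alpha_{d,m}|\le2^{\omega(m)+\omega(d)}n^C.$$
Let $\alpha_d^*$ retain only the terms with $\omega(m)\le J:=\lceil\sqrt n\rceil$. Then $|\alpha_d^*|\le3^{\omega'}2^{\omega(d)}n^C$. Put $\Phi^*=\sum_{d>1}\alpha_d^*\psi_d$. By (5.3),
$$\Phi\ge\Phi^*-(1+|\Phi^*|)\mathbf 1_{\omega'>J}.\tag{5.5}$$

The functions $\Phi^*$, $(\Phi^*)^2$ and $\binom{\omega'}{J+1}$ are short. We evaluate them in the ideal model, where $\mathbb E\,j^{\omega'}\le n^{O_j(1)}$ for each fixed $j$. This gives
$$\mathbb E(\Phi^*)^2\le n^C,\qquad\mathbb P(\omega'>J)\le\frac{(C\log\lambda)^{J+1}}{(J+1)!}+O(D^{-1/10})\le e^{-\sqrt n}.$$
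By Cauchy–Schwarz, the last term in (5.5) has mean at most $n^Ce^{-\sqrt n/2}$.

In the ideal model, any seven of the eight residues modulo $p$ are independent and uniform. So $\mathbb E\prod_\epsilon\psi_{d_\epsilon}(\tau^\epsilon)$ vanishes unless all $d_\epsilon$ equal the same $d$. In that case it equals $\prod_{p\mid d}(p-1)p^{-8}\le d^{-7}$. The coefficients $\alpha_d^*$ are independent of these residues. Hölder's inequality therefore gives
$$\mathbb E\prod_\epsilon\Phi^*(z_1^{\epsilon_1},z_2^{\epsilon_2},z_3^{\epsilon_3})\le n^C\sum_{1<d\subset\mathcal P}\frac{2^{8\omega(d)}}{d^7}+O(D^{-1/10})\le P^{-5}.$$
Three applications of Cauchy–Schwarz bound $|\mathbb E\,\Phi^*f_{12}f_{13}f_{23}|$ by the eighth root of the left side, hence by $P^{-5/8}$. Combine this with (5.5). ∎

### 5.4 Proof of Proposition 2.4

Fix a good $\Gamma$ and a value of $\Xi$. Let $\Phi_{\mathbf c}$ be the function $\Phi$ belonging to $\mathbf c\in[k]^3$, evaluated at the three selected marks. Put $\varepsilon=1/\lambda$.

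First let all $3k$ marks be independent and uniform. Build the product $\prod_{\mathbf c}(1-\varepsilon\Phi_{\mathbf c})$ one factor at a time. When adding the factor $\mathbf c$, fix all marks except its three. Each earlier factor omits at least one of these three. So the earlier product has the form $2^{k^3}f_{12}f_{13}f_{23}$, with the $f_{ij}$ valued in $[0,1]$. Lemma 5.2 gives
$$\mathbb E\prod_{\mathbf c}(1-\varepsilon\Phi_{\mathbf c})\le1+k^32^{k^3}P^{-1/2}\le2.$$
We have $\log(1-\varepsilon\Phi)\ge-\varepsilon\Phi-\varepsilon^2$. Hence the event
$$\mathcal E=\Big\{k^{-3}\sum_{\mathbf c}\Phi_{\mathbf c}\le-2\varepsilon\Big\}$$
has probability at most $2\exp(-\varepsilon^2k^3)$ for uniform marks.

Now return to the actual marks. Apply (2.1) conditionally on $(\Gamma,\Xi)$, and average. This gives
$$\mathbb P(\mathcal E,\ \Gamma\text{ good})\le\frac{k^2\lambda^{C_2}+\log2}{\varepsilon^2k^3-\log2}=O(1/\lambda).$$
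Each $\mathbf c$ gives a graph with the law of $G$, so $\mathbb E[\Phi;\ \Gamma\text{ good}]\ge-o(1)$. By §5.1, with probability $1-o(1)$ the group $\Gamma$ is good and $\pi'=\pi_2$. Together with (5.4), this gives
$$\mathbb E\,F(S/aS,\pi_1,\pi_2)\ge\mathbb E\,F(S/aS,\pi_1,\pi^\circ)-C/u-o(1),$$
uniformly in $F$ and $y$. Since $1/u=10^4\log y/(n\log n)$, Proposition 2.4 follows. This completes the proof of Theorem 1.1. ∎
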